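\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem*{conj*}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{On the rank and subrank of finite permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
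Let $G$ be a finite primitive permutation group, and suppose that a point stabiliser has rank $m$ on a suborbit of maximal length. We prove that either this suborbit is regular, or the rank of $G$ is bounded in terms of $m$. The case $m=2$ is a classical theorem of Manning, and the general case establishes a strong form of Cameron's conjecture on the subrank of a primitive group. We also prove the conjecture for semiprimitive groups, with an explicit bound. In particular, all but finitely many semiprimitive groups of subrank $m$ have a regular suborbit or have rank at most $(m+1)^2/4$. Finally, we give a structure theorem for arbitrary transitive groups of bounded subrank. The proofs do not use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G\leqs\Sym(\Omega)$ be a finite transitive permutation group with point stabiliser $H$. The orbits of $H$ on $\Omega$ are the \emph{suborbits} of $G$, their lengths are the \emph{subdegrees}, and their number is the \emph{rank}. A suborbit is \emph{regular} if it has length $|H|$. Groups of small rank have been studied intensively since the work of Higman \cite{Hig}. The primitive groups of rank $3$ are known (see \cite{L,LS}), and the imprimitive ones are investigated by Devillers et al.\ \cite{DGLPP} and by Huang, Li and Zhu \cite{HLZ}, with further progress in \cite{LLYZ,LYZ}. An important role in \cite{HLZ,LYZ} is played by the \emph{semiprimitive} groups of \cite{BM}, namely the transitive groups whose intransitive normal subgroups are all semiregular.

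In this body of work one assumes that the rank is small and deduces that various induced actions are highly transitive. Here we study the opposite implication, for arbitrary rank: when does the action of $H$ on a suborbit force $G$ to have small rank? The oldest result of this kind is due to Manning (see \cite{Man} and \cite[Theorem 17.7]{Wie}). It implies that if $G$ is primitive and $H$ is $2$-transitive on a suborbit of maximal length, then either $|H|=2$ or $G$ has rank $2$.

Manning's theorem was taken up by Cameron in the 1970s \cite{C1,C2}. The \emph{subrank} of $G$ is the maximum of the ranks of $H$ on the suborbits. If there is a regular suborbit, then the subrank is $|H|$, and the Frobenius groups of prime degree show that it does not bound the rank. The following conjecture says that, for primitive groups, this is the only obstruction.\footnote{See \cite{C2} and the Kourovka Notebook \cite{Kou}. The wording and attribution of the conjecture are given from memory; none of our arguments depends on them.}

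\begin{conj*}[Cameron]
If a finite primitive permutation group has subrank $m$, then either its rank is bounded by a function of $m$, or a point stabiliser has order at most $m$.
\end{conj*}

We are not aware of an earlier proof for general $m$. Our main theorem proves the conjecture, and it shows that, as in Manning's theorem, a hypothesis on a single suborbit is enough.

\begin{theorem}\label{thm:main}
There is a function $f$ with the following property. Let $G$ be a finite primitive permutation group with point stabiliser $H$, let $\Gamma$ be a suborbit of maximal length, and let $m$ be the rank of $H$ on $\Gamma$. Then one of the following holds:
\begin{itemize}
\item[{\rm (a)}] $\Gamma$ is regular and $|H|=m$;
\item[{\rm (b)}] $G$ has rank at most $f(m)$.
\end{itemize}
\end{theorem}

The proof is given in Section \ref{s:main}. The main difficulty is that the hypothesis gives no direct information on the suborbits other than $\Gamma$. We use $\Gamma$ to construct a positive definite function on $G$ with at most $m+1$ values, and the non-abelian idempotent theorem then converts this function into a bounded collection of cosets. We do not compute $f$.

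If the full subrank is bounded, then a different and elementary argument is available. It gives explicit bounds and it applies to all semiprimitive groups. Throughout the paper we set
\[
F(m)=2^{2^{7m^8}}.
\]

\begin{theorem}\label{thm:semi}
Let $G$ be a finite semiprimitive permutation group of rank $r$ and subrank $m$, and assume that $G$ has no regular suborbit. Then the following hold:
\begin{itemize}
\item[{\rm (i)}] $r\leqs F(m)$;
\item[{\rm (ii)}] $r\leqs (m+1)^2/4$, with finitely many exceptions for each $m$.
\end{itemize}
\end{theorem}

The bound in (ii) is attained infinitely often when $m=2$ or $3$, and for general $m$ it cannot be lowered below $2m-2$ (see Example \ref{ex:SL2}). Semiprimitivity cannot be omitted (see Example \ref{ex:product}).

Next we turn to arbitrary transitive groups. Let $\mu(G)$ be the least integer $m$ such that every product of two $(H,H)$-double cosets is a union of at most $m$ double cosets. By Lemma \ref{l:mu}, $\mu(G)$ is at most the subrank. The next theorem says that $\mu(G)$ is bounded precisely when $G$ is built from a group of bounded rank, acting on the orbits of a normal subgroup, and a group with bounded point stabilisers, permuting these orbits.

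\begin{theorem}\label{thm:structure}
Let $G\leqs\Sym(\Omega)$ be a finite transitive permutation group and let $H=G_\a$.
\begin{itemize}
\item[{\rm (i)}] If $\mu(G)\leqs m$ with $m\geqs2$, then $G$ has a normal subgroup $N$ such that $H$ has at most $F(m)$ orbits on $\a^N$ and $|H:H\cap N|\leqs F(m)$.
\item[{\rm (ii)}] Conversely, if $N$ is a normal subgroup of $G$ such that $H$ has at most $a$ orbits on $\a^N$ and $|H:H\cap N|\leqs c$, then $\mu(G)\leqs ac^3$.
\end{itemize}
\end{theorem}

The closest earlier result is the theorem of Schlichting \cite{Sch} and Bergman and Lenstra \cite{BL}. There the subdegrees are assumed to be bounded, and one obtains a normal subgroup $N$ with $|\a^N|$ and $|H:H\cap N|$ bounded. In Theorem \ref{thm:structure}, the number of points is replaced by the number of suborbits. The same replacement can be made in B.H. Neumann's theorem \cite{N} on groups with bounded conjugacy classes.

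\begin{corol}\label{cor:classes}
Let $X$ be a finite group. If every product of two conjugacy classes of $X$ is a union of at most $m$ classes, then the number of classes of $X$ contained in $X'$ is bounded in terms of $m$. Conversely, if $X'$ is a union of $c$ classes, then every product of two classes is a union of at most $c$ classes.
\end{corol}

None of these results relies on the classification of finite simple groups. They bound the rank rather than list the groups, and our bounds are unlikely to be optimal. Example \ref{ex:O2} shows that $f(m)\geqs 2m-3$ for infinitely many $m$.

\begin{prob}
Does Theorem \ref{thm:main} hold with a linear function $f$? For fixed $m$, can $f(m)$ be replaced by $m$ if finitely many groups are excluded?
\end{prob}

\subsection*{Notation}

We write $n=|\Omega|$ and $H=G_\a$. The orbits of $G$ on $\Omega\times\Omega$ are its \emph{orbitals}. For relations $R,S$ on $\Omega$, we set $R(x)=\{y:(x,y)\in R\}$, we write $R^*$ for the transpose of $R$, and we put
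\[
RS=\{(x,z):(x,y)\in R\mbox{ and }(y,z)\in S\mbox{ for some }y\}.
\]
If $R$ is $G$-invariant, then $|R(x)|=|R^*(x)|$ is the \emph{valency} of $R$. Note that $\mu(G)$ is the maximal number of orbitals in a product of two orbitals. Block systems are allowed to be trivial, and $1_A$ is the characteristic function of a set $A$.

\section{Preliminaries}\label{s:pre}

\subsection{Orbitals and double cosets}

\begin{lem}\label{l:CS}
If a finite group acts transitively on $\Delta_1$ and on $\Delta_2$, with ranks $r_1$ and $r_2$, then it has at most $\sqrt{r_1r_2}$ orbits on $\Delta_1\times\Delta_2$.
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality to the two permutation characters.
\end{proof}

\begin{lem}\label{l:mu}
If $G$ is transitive of subrank $m$, then $\mu(G)\leqs m$.
\end{lem}

\begin{proof}
Let $R$ and $S$ be orbitals. Every orbital in $RS$ meets $R^*(\a)\times S(\a)$, and $H$ has at most $m$ orbits on this set by Lemma \ref{l:CS}.
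\end{proof}

\begin{lem}\label{l:coset}
Let $U$ and $J$ be subgroups of a finite group $G$, let $x\in G$ and put $\widetilde J=xJx^{-1}$.
\begin{itemize}
\item[{\rm (i)}] If $xJ$ contains a proportion at least $\eta>0$ of some double coset $UzU$, then $U\cap J$ and $U\cap\widetilde J$ have index at most $1/\eta$ in $U$.
\item[{\rm (ii)}] If there are at most $c$ double cosets of $U\cap J$ in $J$, and at most $c$ double cosets of $U\cap\widetilde J$ in $\widetilde J$, then $xJ$ meets at most $c$ double cosets of $U$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), we have $uzu'\in xJ$ for a proportion at least $\eta$ of the pairs $(u,u')\in U^2$. For fixed $u$, the set of suitable $u'$ is empty or a left coset of $U\cap J$. For fixed $u'$, the set of suitable $u$ is empty or a right coset of $U\cap\widetilde J$. This proves (i).

For (ii), left multiplication by $x^{-1}$ maps the $(U\cap\widetilde J,U\cap J)$-double cosets in $xJ$ to the $(x^{-1}(U\cap\widetilde J)x,U\cap J)$-double cosets in $J$. There are at most $c$ of these by Lemma \ref{l:CS}.
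\end{proof}

\subsection{Groups with bounded subdegrees}

We need an explicit form of the theorem of Schlichting, Bergman and Lenstra in which the normal subgroup is described by fixed points. The rearrangement in the proof is the one used in Dietzmann's lemma. Put $w(s)=(2s^2)^{2s^2}$.

\begin{lem}\label{l:bounded}
Let $G$ be a finite group acting transitively on $\Sigma$, with all subdegrees at most $s$. Let $X$ be the set of elements of $G$ fixing at least $|\Sigma|/(2s)$ points, and let $N=\la X\ra$. Then $N$ is normal in $G$, and for each $\sigma\in\Sigma$ we have $|G_\sigma:N_\sigma|\leqs 2s$ and $|\sigma^N|\leqs w(s)$.
\end{lem}

\begin{proof}
The set $X$ contains $1$ and is closed under inversion and conjugation. The average number of fixed points of an element of $G_\sigma$ is the rank, which is at least $|\Sigma|/s$. Hence
\[
\frac{|G_\sigma|}{s}\leqs |X\cap G_\sigma|+\frac{|G_\sigma|}{2s},
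\]
and so $|G_\sigma:N_\sigma|\leqs 2s$.

Observe that, given any list of $\ell$ elements of $X$, some point is fixed by at least $\ell/(2s)$ of them. If the elements in the list map $\sigma$ to distinct points, it follows that $\ell/(2s)\leqs s$. Thus each point has at most $2s^2$ images under $X$.

Now write a given point of $\sigma^N$ as $\sigma^{g_1\cdots g_\ell}$, with $g_i\in X$ and $\ell$ minimal. Choose a point $\tau$ fixed by $a\geqs\ell/(2s)$ of the $g_i$. Moving these factors to the left by the rule $gh=h(h^{-1}gh)$, we obtain
\[
g_1\cdots g_\ell=h_1\cdots h_a\,g_1'\cdots g'_{\ell-a},\qquad h_i\in X\cap G_\tau,\quad g'_i\in X.
\]
The orbit of $\sigma$ under $\la X\cap G_\tau\ra$ has length at most $s$, so $\sigma^{h_1\cdots h_a}$ is the image of $\sigma$ under a product of at most $s-1$ elements of $X$. By minimality $a\leqs s-1$, whence $\ell<2s^2$. Therefore $|\sigma^N|\leqs w(s)$.
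\end{proof}

\begin{cor}\label{c:regular}
Let $G$ be semiprimitive and let $\calB$ be a block system on which $G$ has all subdegrees at most $s$. Then either $|\calB|\leqs w(s)$, or $G$ has a regular suborbit on $\Omega$.
\end{cor}

\begin{proof}
Apply Lemma \ref{l:bounded} with $\Sigma=\calB$, and suppose that $|\calB|>w(s)$. Then $N$ is intransitive on $\Omega$, so $H\cap N=1$. As $H$ fixes a block, this gives $|H|\leqs 2s$. Moreover, each non-identity element of $H$ lies outside $X$ and so fixes fewer than $|\calB|/(2s)$ blocks. Hence some block is fixed by no such element, and its points lie in regular suborbits.
\end{proof}

\subsection{The idempotent theorem}

Let $G$ be a finite group. The \emph{algebra norm} $\|\psi\|_{A(G)}$ of a function $\psi:G\to\mathbb{C}$ is the minimum of $\|u\|\|v\|$ over all expressions $\psi(g)=\la u^g,v\ra$, where $u$ and $v$ are vectors in a unitary representation of $G$. This is the usual norm on the Fourier algebra. The constant function $1$ has norm $1$, and by taking tensor products one sees that the norm is submultiplicative for pointwise multiplication.

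The following is the main theorem of Sanders \cite{San}. It is a quantitative form of Host's extension \cite{Host} of Cohen's idempotent theorem.

\begin{thm}\label{t:sanders}
For each $M$ there is an integer $L(M)$ with the following property. If $G$ is a finite group and $A\subseteq G$ satisfies $\|1_A\|_{A(G)}\leqs M$, then
\[
1_A=\sum_{j=1}^{L}\pm1_{C_j},
\]
where $L\leqs L(M)$ and each $C_j$ is a left coset of a subgroup of $G$.
\end{thm}

\section{The proof of Theorem \ref{thm:main}}\label{s:main}

We will deduce Theorem \ref{thm:main} from the following result, in which $\Gamma$ need not have maximal length.

\begin{prop}\label{p:main}
For each $m$ there is an integer $c(m)$ with the following property. Let $G$ be a finite primitive group with a suborbit $\Gamma$ of length $k$. Suppose that $\Gamma\times\Gamma$ meets at most $m$ orbitals, each of valency at most $mk$. Then either $k\leqs c(m)$, or $G$ has rank at most $c(m)$.
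\end{prop}

Suppose this is false for some $m$. Then there is a sequence of pairs $(G,\Gamma)$ satisfying the hypothesis along which both $k$ and the rank tend to infinity. Fix a non-principal ultrafilter on the index set. Until the proposition is proved, all groups, sets and numbers are understood to be sequences, with the index suppressed. Limits are taken along the ultrafilter, and statements are asserted for a set of indices in the ultrafilter. In particular, a choice among boundedly many alternatives may be assumed not to depend on the index.

For non-negative $a$ and positive $b$, we write $a\lesssim b$ if $a/b$ is bounded, $a\ll b$ if $a/b\to0$, and $a\asymp b$ if $a\lesssim b\lesssim a$. For positive $a$ and $b$, exactly one of $a\ll b$, $a\asymp b$ and $b\ll a$ holds.

\subsection{A decomposition into cosets}

For $z=\a^g$ put $\Gamma(z)=\Gamma^g$, and set $\Delta(x)=\{z:x\in\Gamma(z)\}$, so that $|\Delta(x)|=k$. The relation
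\[
R=\{(x,y):\Delta(x)\cap\Delta(y)\ne\emptyset\}
\]
is the union of the orbitals meeting $\Gamma\times\Gamma$, so it has valency at most $m^2k$. Let $v$ be the unit vector $k^{-1/2}1_{\Delta(\a)}$ in the permutation module, and define
\[
\varphi(g)=\la v^g,v\ra=\frac{|\Delta(\a)\cap\Delta(\a^g)|}{k}\qquad(g\in G).
\]
Then $0\leqs\varphi\leqs1$ and $\|\varphi\|_{A(G)}\leqs1$. The function $\varphi$ is constant on the double cosets of $H$, and its support consists of at most $m$ of them, each of size at most $mk|H|$. Double counting gives
\begin{equation}\label{e:sum}
\sum_{g\in G}\varphi(g)=k|H|.
\end{equation}

Let $A$ be the union of those double cosets in the support on which $\varphi$ has a positive limit. Thus $\varphi\gtrsim1$ uniformly on $A$, and $\varphi\ll1$ uniformly outside $A$. Let $V_1$ and $V_0$ be the sets of values taken by $\varphi$ on $A$ and on $G\setminus A$, respectively. Evaluating both sides at an element of $G$ shows that
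\[
1_A=1-\prod_{a\in V_1}\Bigl(1-\prod_{b\in V_0}\frac{\varphi-b}{a-b}\Bigr).
\]
Here $|V_0|+|V_1|\leqs m+1$ and $a-b\gtrsim1$, so $\|1_A\|_{A(G)}$ is bounded. By Theorem \ref{t:sanders}, there is a constant $L$ such that
\begin{equation}\label{e:cosets}
1_A=\sum_{j=1}^L\pm1_{C_j},
\end{equation}
where $C_j$ is a left coset of a subgroup $K_j$.

Given $J\leqs G$, we say that $C_j$ is \emph{thin for $J$} if $|J\cap K_j|\ll|J|$. Note that $C_j$ meets each left coset of $J$ in at most $|J\cap K_j|$ elements.

\begin{lem}\label{l:constant}
Every subgroup $J\leqs G$ has a normal subgroup $J_0$ of bounded index with the following property: on each left coset of $J_0$, the function $1_A$ is constant outside the union of the $C_j$ that are thin for $J$.
\end{lem}

\begin{proof}
Intersect $J$ with all the $K_j$ for which $C_j$ is not thin, and let $J_0$ be the core in $J$ of this intersection. Then $|J:J_0|$ is bounded, and each $C_j$ that is not thin is a union of left cosets of $J_0$. Now use \eqref{e:cosets}.
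\end{proof}

\subsection{The length of $\Gamma$}

We first show that $\Gamma$ contains a positive proportion of the points. This is the only step in the proof of Proposition \ref{p:main} that requires primitivity.

\begin{lem}\label{l:almostblock}
There is a subset $O\subseteq\Omega$ such that
\begin{itemize}
\item[{\rm (i)}] $|O|\asymp k$;
\item[{\rm (ii)}] each point lies in boundedly many members of $\calO=\{O^g:g\in G\}$;
\item[{\rm (iii)}] $|O\cap\Gamma(z)|\gtrsim k$ for some $z\in\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{e:sum}, the sum of $\varphi$ over some double coset $T$ of $H$ is at least $k|H|/m$. Then $\varphi\geqs1/m^2$ on $T$, so $T\subseteq A$, and $|T|\asymp|A|\asymp k|H|$. Call a subset $Y\subseteq G$ \emph{substantial} if $|Y\cap T|\gtrsim|T|$. Among the substantial intersections of subfamilies of $\{C_1,\dots,C_L\}$, including the empty intersection $G$, choose one of minimal size. This is a left coset $C$ of a subgroup $J$.

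Take $J_0$ as in Lemma \ref{l:constant}. Since $|J:J_0|$ is bounded, some coset $C_0=xJ_0\subseteq C$ is substantial. If $C_j$ is thin for $J$, then $|C\cap C_j|\ll|C|$, so $C\cap C_j$ is not substantial. Hence $C_0$ contains an element of $T$ lying in no thin coset, and the constant given by Lemma \ref{l:constant} for $C_0$ is $1$. Therefore $|C_0\setminus A|\ll|C_0|$. It follows that $|J_0|\asymp k|H|$, and that the average of $\varphi$ over $C_0$ has a positive limit.

Put $\b=\a^x$ and $O=\b^{J_0}$. By Lemma \ref{l:coset}(i), the index
\[
|G_\b:G_\b\cap J_0|=|H:H\cap xJ_0x^{-1}|
\]
is bounded. Thus $|O|\asymp|J_0|/|H|\asymp k$. The number of members of $\calO$ through a point is
\[
\frac{|\calO||O|}{n}\leqs\frac{|G:J_0|\,|J_0:G_\b\cap J_0|}{n}=|G_\b:G_\b\cap J_0|,
\]
which gives (ii). Finally, (iii) follows from
\[
\frac1k\sum_{z\in\Delta(\a)}|O\cap\Gamma(z)|=\frac1k\sum_{y\in O}|\Delta(\a)\cap\Delta(y)|=\frac{|O|}{|C_0|}\sum_{g\in C_0}\varphi(g)\gtrsim k.\qedhere
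\]
\end{proof}

\begin{lem}\label{l:dense}
We have $n\lesssim k$.
\end{lem}

\begin{proof}
By Lemma \ref{l:almostblock}(iii) and transitivity, there is a constant $\eta>0$ such that
\[
\Sigma(z)=\{O'\in\calO:|O'\cap\Gamma(z)|\geqs\eta k\}
\]
is non-empty for every $z\in\Omega$. Say that $O',O''\in\calO$ are \emph{linked} if both belong to $\Sigma(z)$ for some $z$. In this case $|R\cap(O'\times O'')|\geqs\eta^2k^2$. On the other hand, $R$ has valency at most $m^2k$, so parts (i) and (ii) of Lemma \ref{l:almostblock} give
\[
\sum_{O''\in\calO}|R\cap(O'\times O'')|\lesssim k^2.
\]
Hence each $O'$ is linked to boundedly many members of $\calO$. In particular, the sets $\Sigma(z)$ have bounded size, and each $O'$ belongs to boundedly many distinct such sets.

Since $|\calO|\lesssim n/k\ll n$, the map $z\mapsto\Sigma(z)$ is not injective. It is $G$-equivariant, so its fibres form a block system, and by primitivity it is constant. Thus $\Sigma(z)$ is $G$-invariant and so equals $\calO$. Therefore $\calO$ is a cover of $\Omega$ by boundedly many sets of size $|O|\asymp k$.
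\end{proof}

\begin{cor}\label{c:dense}
For every subgroup $J\leqs G$ we have $|A\cap J|\gtrsim|J|$.
\end{cor}

\begin{proof}
The average of $\varphi$ over $J$ is the squared norm of the projection of $v$ onto the space of $J$-fixed vectors. This space contains the constant vectors, so the average is at least $k/n\gtrsim1$. The result follows, since $\varphi\leqs1$ on $A$ and $\varphi\ll1$ outside $A$.
\end{proof}

\subsection{Bounding the rank}

Call a subgroup $J\leqs G$ \emph{wide} if $|H:H\cap J|$ is bounded. Call it \emph{tame} if it is wide and the number of double cosets of $H\cap J$ in $J$ is bounded. The latter condition is unaffected if $H\cap J$ is replaced by a subgroup of bounded index.

\begin{lem}\label{l:sizes}
If $J$ is wide, then $A\cap J$ is a union of boundedly many double cosets of $H\cap J$, and $|J|\asymp|T|$ for one of the double cosets $T$ of $H$ contained in $A$.
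\end{lem}

\begin{proof}
Put $U=H\cap J$ and $c=|H:U|$. For every $g\in G$ we have
\[
|HgH|\geqs|UgU|=\frac{|U|^2}{|U\cap U^g|}\geqs\frac{|HgH|}{c^2}.
\]
Hence $A\cap J$ is a union of at most $mc^2$ double cosets of $U$. If $UgU$ is the largest of them, then Corollary \ref{c:dense} gives $|J|\asymp|UgU|\asymp|HgH|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Since the rank tends to infinity, $G$ is wide but not tame. By Lemma \ref{l:sizes}, the orders of wide subgroups fall into at most $m$ classes under $\asymp$. We may therefore choose a wide subgroup $J$, which is not tame, such that every wide subgroup $M\leqs G$ with $|M|\ll|J|$ is tame.

Take $J_0$ as in Lemma \ref{l:constant} and put $U=H\cap J_0$, which has bounded index in $H$. The cosets that are thin for $J$ cover a proportion of $J_0$ tending to $0$. So Corollary \ref{c:dense} shows that the constant value of $1_A$ on the rest of $J_0$ is $1$. Thus $J_0\setminus A$ is covered by at most $L$ cosets $y_jM_j$, where $y_j\in J_0$, $M_j\leqs J_0$ and $|M_j|\ll|J|$.

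We now count the double cosets of $U$ in $J_0$. By Lemma \ref{l:sizes}, boundedly many are contained in $A$. Any other is disjoint from $A$, so a proportion at least $1/L$ of it lies in one of the cosets $y_jM_j$. For each $j$ arising in this way, Lemma \ref{l:coset}(i) shows that both $M_j$ and $y_jM_jy_j^{-1}$ are wide. By the choice of $J$ they are tame, and then Lemma \ref{l:coset}(ii) shows that $y_jM_j$ meets boundedly many double cosets of $U$. Hence $J_0$ is tame.

Finally, $J$ is a union of boundedly many cosets $yJ_0$, and $yJ_0y^{-1}=J_0$ for $y\in J$. By Lemma \ref{l:coset}(ii), each of these cosets meets boundedly many double cosets of $U$. So $J$ is tame, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $H$ has $m$ orbits on $\Gamma\times\Gamma$ and all subdegrees are at most $k=|\Gamma|$, Proposition \ref{p:main} applies. So we may assume that $k\leqs c(m)$. Now apply Corollary \ref{c:regular} to the partition of $\Omega$ into singletons. Either $n\leqs w(c(m))$, which bounds the rank, or there is a regular suborbit. In the latter case $\Gamma$ is regular, as it has maximal length, and so $m=|H|$.
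\end{proof}

\section{The proof of Theorem \ref{thm:structure}}\label{s:structure}

From now on we work with individual groups again. For $m\geqs2$ we set
\[
t=5m^7,\qquad s=2m^{t+8}.
\]
Since $\log_2m<0.54m$, we have $2s\leqs2^{3m^8}$, and it follows that
\begin{equation}\label{e:F}
2s\leqs m^4w(s)\leqs 2^{7m^8\cdot2^{6m^8}}\leqs F(m).
\end{equation}

The key step is the following proposition. Its proof uses the random sampling method of Croot and Sisask \cite{CS}. In general this method only yields approximately invariant sets, but here the small number of orbitals turns them into genuine blocks.

\begin{prop}\label{p:blocks}
Let $G$ be transitive with $\mu(G)\leqs m$, where $m\geqs2$. Then $G$ has a block system $\calB$ such that
\begin{itemize}
\item[{\rm (i)}] each block meets at most $m^4$ orbits of $H$;
\item[{\rm (ii)}] every subdegree of $G$ on $\calB$ is at most $s$.
\end{itemize}
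\end{prop}

\begin{proof}
Let $D$ be an orbital of maximal valency $k$. In the Euclidean space $\mathbb{R}^\Omega$, put
\[
e_z=1_{D^*(z)},\qquad u_x=\frac1k\sum_{z\in D(x)}e_z.
\]
The entries of $u_x$ have sum $k$, and its support $DD^*(x)$ has size at most $mk$. Hence $\|u_x\|^2\geqs k/m$. Define
\[
S=\{(x,y):\|u_x-u_y\|^2\leqs8k/t\},
\]
which is a reflexive, symmetric and $G$-invariant relation.

We claim that $S$ has valency at least $k/(2m^t)$. Say that a tuple $(z_1,\dots,z_t)$ is \emph{good for $x$} if it lies in $D(x)^t$ and
\[
\Bigl\|\frac1t\sum_{i=1}^te_{z_i}-u_x\Bigr\|^2\leqs\frac{2k}{t}.
\]
The mean of the left-hand side over $D(x)^t$ is $(k-\|u_x\|^2)/t\leqs k/t$, so at least $k^t/2$ tuples are good for $x$. Let $x$ range over the $k$ points of $D^*(\a)$. All the tuples concerned have their entries in $D^*D(\a)$, a set of size at most $mk$. Thus some tuple is good for at least $k/(2m^t)$ points. Any two of these points are related by $S$, and the claim follows.

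If $(x,y)\in S^j$ with $j\leqs m^3$, then
\[
\|u_x-u_y\|^2\leqs\frac{8m^6k}{t}<\frac{2k}{m}\leqs\|u_x\|^2+\|u_y\|^2.
\]
So the supports of $u_x$ and $u_y$ meet, and $(x,y)\in DD^*DD^*$. The latter relation is a union of at most $m^3$ orbitals. Therefore two consecutive terms of the chain $S^0\subseteq S^1\subseteq\dots\subseteq S^{m^3}$ are equal. Their common value $P$ is a $G$-invariant equivalence relation which contains $S$ and consists of at most $m^3$ orbitals. Let $\calB$ be the set of its classes.

Let $y\in\Omega$ and let $E$ be the orbital containing $(\a,y)$. The block $P(y)$ lies in $EP(\a)$, and $EP$ consists of at most $m^4$ orbitals. This proves (i). The images of $P(y)$ under the stabiliser of $P(\a)$ all lie in $PEP(\a)$, which has size at most $m^8k$. Each block has size at least $k/(2m^t)$, so there are at most $2m^{t+8}=s$ such images.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
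For (i), take $\calB$ as in Proposition \ref{p:blocks}, and let $N$ be the normal subgroup given by Lemma \ref{l:bounded} with $\Sigma=\calB$. Since $H$ fixes a block, we have $|H:H\cap N|\leqs2s$. The set $\a^N$ lies in a union of at most $w(s)$ blocks, so $H$ has at most $m^4w(s)$ orbits on it. Now apply \eqref{e:F}.

For (ii), note that $N_\a$ has at most $ac$ orbits on $\a^N$. As $G$ permutes the $N$-orbits transitively, $N$ has rank at most $ac$ on each of them. By Lemma \ref{l:CS}, each $N$-orbit therefore meets at most $ac$ orbits of $H$. Let $R$ and $S$ be orbitals. The set $R(\a)$ meets at most $c$ orbits of $N$. Likewise $S(x)$ meets at most $c$ orbits of $N$, and these depend only on $x^N$. Thus $RS(\a)$ meets at most $c^2$ orbits of $N$, and $RS$ consists of at most $ac^3$ orbitals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
We may assume that $m\geqs2$. Let $G$ be the group generated by the left and right translations of $X$, and take $\a=1$. The suborbits are the conjugacy classes, and $\mu(G)\leqs m$. The blocks in Proposition \ref{p:blocks} are the cosets of a normal subgroup $M$ of $X$. Each coset meets at most $m^4$ classes, and the classes of $X/M$ have size at most $s$. By the theorem of Neumann \cite{N}, in the quantitative form due to Wiegold \cite{Wg}, the derived subgroup of a group with classes of size at most $s$ has order bounded in terms of $s$. So $X'$ is covered by boundedly many cosets of $M$, as required.

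Conversely, a product of two classes lies in a single coset of $X'$. An element $g\in X$ centralises either $0$ or $|C_{X'}(g)|$ elements of this coset. By the orbit-counting lemma, the coset contains at most as many classes as $X'$ does.
\end{proof}

\section{The proof of Theorem \ref{thm:semi}}\label{s:semi}

We will use Jordan's theorem \cite[Theorem 14.12]{I}: there is a function $\iota$ such that every finite subgroup of $\mathrm{GL}_d(\mathbb{C})$ has an abelian normal subgroup of index at most $\iota(d)$.

\begin{lem}\label{l:jordan}
Suppose $G$ is semiprimitive and $\mathbb{C}^\Omega$ has a non-trivial irreducible constituent of dimension $d$. Then $|H|\leqs\iota(d)$.
\end{lem}

\begin{proof}
Let $M$ be the kernel of this constituent. Then $M$ is intransitive, since it fixes a non-constant vector. Choose a normal subgroup $Q\geqs M$ of $G$ with $Q/M$ abelian and $|G:Q|\leqs\iota(d)$. It suffices to show that $Q_\a=1$, and this is clear if $Q$ is intransitive. If $Q$ is transitive, then it induces a transitive abelian group on the set of $M$-orbits. So $Q_\a$ lies in the kernel of the action of $G$ on this set. This kernel is intransitive, and hence semiregular.
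\end{proof}

The proof of part (ii) below uses the eigenvalue multiplicity argument familiar from Gowers' work on quasirandom groups \cite{Gow}.

\begin{proof}[Proof of Theorem \ref{thm:semi}]
As there is no regular suborbit, we have $m\geqs2$. By Lemma \ref{l:mu}, we may take $\calB$ as in Proposition \ref{p:blocks}. Then $|\calB|\leqs w(s)$ by Corollary \ref{c:regular}, so $r\leqs m^4w(s)\leqs F(m)$. This proves (i).

Suppose that (ii) fails for some $m$, and take a sequence of counterexamples with $n\to\infty$. By (i), we may pass to a subsequence in which the rank is a constant $r$, and label the orbitals $R_1,\dots,R_r$ so that their valencies $k_i$ satisfy $k_i/n\to\delta_i$. Call $R_i$ \emph{dense} if $\delta_i>0$, and let $b\geqs1$ be the number of dense orbitals. Let $d$ be the least dimension of a non-trivial constituent of $\mathbb{C}^\Omega$. Since $n\leqs r|H|$, Lemma \ref{l:jordan} implies that $d\to\infty$.

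Let $A_i$ be the adjacency matrix of $R_i$, and let $E_i$ be obtained by subtracting $k_i/n$ from each entry. Then $E_i$ commutes with $G$, its row and column sums are zero, and $\tr(E_iE_i^{\mathsf T})\leqs n^2$. Each non-zero eigenvalue of $E_iE_i^{\mathsf T}$ has multiplicity at least $d$, so $E_i$ has operator norm at most $n/\sqrt d$. Therefore
\[
\bigl|\tr(A_iA_jA_\ell^{\mathsf T})-k_ik_jk_\ell\bigr|=\bigl|\tr(E_iE_jE_\ell^{\mathsf T})\bigr|\leqs n^3/\sqrt d=o(n^3).
\]
It follows that, for large $n$, the product of any two dense orbitals contains all $b$ dense orbitals. By Lemma \ref{l:mu}, it contains at most $m-b$ others.

Fix a dense orbital $D$ and let $x,y\in\Omega$. There are only $o(n)$ points $z$ such that $(z,y)$ lies in an orbital that is not dense. So for large $n$, some $z\in D(x)$ has $(z,y)$ in a dense orbital. Thus every orbital is contained in one of the $b$ products $DR_j$ with $R_j$ dense, and
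\[
r\leqs b+b(m-b)=b(m+1-b)\leqs\frac{(m+1)^2}{4}.
\]
This contradiction completes the proof.
\end{proof}

\section{Concluding remarks}\label{s:rmks}

We finish with the examples mentioned in Section \ref{s:intro}. The first uses the actions of linear groups studied in \cite[Section 4]{HLZ}.

\begin{ex}\label{ex:SL2}
Let $C$ be a subgroup of index $c$ in $\mathbb{F}_q^\times$ with $|C|>1$ odd. For each $c$ there are infinitely many such $q$. Let $G=\SL_2(q)$ act on the set of $C$-orbits on the non-zero vectors of $\mathbb{F}_q^2$. The action is faithful and $Z(G)$ is semiregular, so $G$ is semiprimitive. A point stabiliser has order $q|C|$, fixes $c$ points and has $c$ orbits of length $q$. On each of the latter it induces the group of maps $x\mapsto ax+b$ with $a\in C$ and $b\in\mathbb{F}_q$, which has rank $c+1$. Thus $G$ has subrank $m=c+1$ and rank $2m-2$, and it has no regular suborbit. For $m=2$ and $m=3$, this rank equals $\lfloor(m+1)^2/4\rfloor$.
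\end{ex}

\begin{ex}\label{ex:product}
Let $X$ be a finite group acting regularly on itself, and let $G=S_a\times X$ act on $\{1,\dots,a\}\times X$, where $a\geqs4$. Then $G$ has subrank $2$ and rank $2|X|$, and it has no regular suborbit. So Theorems \ref{thm:main} and \ref{thm:semi} fail for general transitive groups. In Theorem \ref{thm:structure} we may take $N=S_a$.
\end{ex}

\begin{ex}\label{ex:O2}
Let $p$ be an odd prime and let $G=\mathbb{F}_p^2{:}\mathrm{O}_2^-(p)$, which is primitive of degree $p^2$. The point stabiliser is dihedral of order $2(p+1)$. It has $p-1$ orbits on the non-zero vectors, and it acts on each as the symmetry group of a $(p+1)$-gon. Hence there is no regular suborbit, the subrank is $m=(p+3)/2$, and the rank is $p=2m-3$.
\end{ex}

\end{document}
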